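\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage{geometry}

\newcommand{\dbar}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Ok}{\mathcal O}
\newcommand{\Gr}{\mathcal G}
\newcommand{\Nb}{\mathcal N}
\newcommand{\Cut}{\mathcal C}
\newcommand{\Mx}{\mathcal M}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The Levi problem in codimension two]{The $\dbar$-equation and the Levi problem along singularities of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $\dbar$-equation on locally Stein domains over a normal Stein space $X$ which is singular in codimension two. If $\dim X\geq 3$ and the resolution graph of the transversal surface singularity is not star-shaped, we construct a locally Stein Riemann domain on which the equation is not always solvable. If $\dim X\geq4$ and the graph contains a cycle, we find such a domain inside $X$. As applications, Oka's theorem on Riemann domains fails in dimension three, which is the lowest possible, and the Levi problem has a negative answer on a normal hypersurface.
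\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the global $\dbar$-equation on domains over singular Stein spaces. A \emph{Riemann domain} over a complex space $X$ is a complex space $\Omega$ with a locally biholomorphic map to $X$. It is \emph{locally Stein} if every point of $X$ has a neighborhood whose preimage is Stein. Over a Stein manifold, such a domain is Stein by the theorems of Oka \cite{Ok} and Docquier--Grauert \cite{DG}. Its Dolbeault groups $H^{0,q}(\Omega)$, $q\geq1$, therefore vanish.

On singular varieties, local solutions of the $\dbar$-equation are provided by the Koppelman formulas of Andersson--Samuelsson \cite{AS}. L\"ark\"ang--Ruppenthal \cite{LR} estimated these formulas on the $A_1$-singularity by lifting them to its double covering by $\C^2$. The same covering settles the global question there. A locally Stein Riemann domain over $A_1\times\C^m$ is a finite quotient of one over $\C^{m+2}$, and so it is Stein.

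Whether locally Stein implies Stein over an arbitrary Stein space is the \emph{Levi problem}. It is posed for open subsets and for Riemann domains, see \cite[Questions 1 and 1$'$]{Co}. Kusakabe--Ohsawa \cite[Theorem 1.7]{KO} recently gave a counterexample in a space of dimension four whose singular set has codimension three. One would now like to know which singularities cause the failure, and in which dimension it begins.

We consider the simplest non-isolated singularities of a normal space, those of codimension two. Let $Z$ be a component of $X_{\rm sing}$ of codimension two. At a general point of $Z$, the space $X$ is an equisingular family of normal surface singularities. We call the dual graph of their minimal good resolution the \emph{transversal graph} along $Z$. A \emph{node} is a vertex of valence at least three or of positive genus. The graph is \emph{star-shaped} if it is a tree with at most one node. By \cite{Ne}, this means that the link is Seifert fibred, as it is for quasi-homogeneous singularities.

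Our main results show that the topology of the transversal singularity is enough to obstruct the $\dbar$-equation.

\begin{thm}\label{thm:riemann}
Let $X$ be a normal Stein space of pure dimension $n\geq3$, and let $Z$ be a component of $X_{\rm sing}$ of codimension two. Assume that the transversal graph along $Z$ is not star-shaped. Then there is a connected, locally Stein Riemann domain $\Omega$ over $X$, with image in $X_{\rm reg}$, such that $H^{0,1}(\Omega)\neq0$. In particular, $\Omega$ is not Stein.
\end{thm}

With a cycle in the graph and one more dimension, the domain can be placed inside $X$.

\begin{thm}\label{thm:open}
Let $X$ be a normal Stein space of pure dimension $n\geq4$, and let $Z$ be a component of $X_{\rm sing}$ of codimension two. Assume that the transversal graph along $Z$ contains a cycle. Then $X$ has a connected, relatively compact, locally Stein open subset $D\subset X_{\rm reg}$ such that $H^{0,1}(D)\neq0$. In particular, $D$ is not Stein.
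\end{thm}

Consider for instance the surface
$$Y=\{z_1z_2z_3+z_1^4+z_2^4+z_3^4=0\}\subset\C^3.$$
Its only singular point is the origin. One blow-up resolves it, and the exceptional curve is the triangle $\{z_1z_2z_3=0\}\subset\mathbb P^2$. This gives the following.

\begin{cor}\label{cor:hyp}
(i) There is a locally Stein, non-Stein Riemann domain over the normal hypersurface $Y\times\C\subset\C^4$.

(ii) The normal hypersurface $Y\times\C^2\subset\C^5$ contains a bounded, locally Stein, non-Stein domain.
\end{cor}

Part (i) answers \cite[Question 1$'$]{Co} in dimension three. The answer is positive in lower dimensions by \cite{CD2}. To our knowledge, no counterexample was known in dimension three, and none on a normal space with hypersurface singularities.

\begin{ex}
Theorem \ref{thm:riemann} applies to many rational singularities. Take the tree with two adjacent vertices of valence three and four leaves, each vertex being a rational curve of self-intersection $-3$. By \cite{Gr} and \cite{Ar}, it is the graph of a normal Stein surface $Y'$ with one rational singular point. Oka's theorem thus fails over the threefold $Y'\times\C$, which has rational singularities.
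\end{ex}

We do not prove a converse to either theorem. Nor do we settle Col\c toiu's conjecture \cite[Conjecture 1]{Co} that locally Stein \emph{open subsets} of Stein threefolds are Stein.

The proofs take place on an infinite cyclic covering of the regular part. For a cusp such as $Y$, this covering is a quotient of a product of two half-planes, and the imaginary parts $a,b$ of the two coordinates are pluriharmonic. The deck transformation multiplies them by $\mu$ and $1/\mu$ for some $\mu>1$. In general there are no such coordinates, and we construct substitutes which are pluriharmonic up to a small error. For Theorem \ref{thm:open}, we cut a fundamental strip $\{h<b<\mu h\}$ out of the covering and let it move with two variables along $Z$. The main point is to choose the motion so that the strip stays embedded in $X$, while no plurisubharmonic function can tend to infinity along it.

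The following earlier results are closest to ours.
\begin{itemize}
\item For isolated singularities, the Levi problem has a positive answer. This is proved in \cite{AN} for open subsets and in \cite{CD2} for Riemann domains. For complements of hypersurfaces in threefolds it is proved in \cite{CD1}.
\item Non-Stein bundles with Stein base and fibre are constructed in \cite{Sk,De,CL}. We borrow from these papers the use of Lelong's growth inequality along the base. For a cusp, the domain in Theorem \ref{thm:riemann} is essentially a piece of the C{\oe}ur\'e--Loeb bundle \cite{CL}.
\item That bundle is realized in \cite{Pr} as an open subset of a Stein space. The example of \cite{KO} lies in the product of $\C^*$ with a normal Stein threefold which has one singular point and contains the bundle.
\item Stein coverings of punctured surface singularities are constructed in \cite{CT}. Corollary \ref{cor:stein} below is a version with parameters for coverings that come from the graph.
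\end{itemize}

The article is arranged as follows. Section \ref{sec:covering} describes the covering and contains the estimates on it. Theorem \ref{thm:riemann} is proved in Section \ref{sec:riemann}, and Theorem \ref{thm:open} in Section \ref{sec:open}. Appendix \ref{sec:app} contains two elementary lemmas used in these proofs.

\section{The infinite cyclic covering of the singularity}\label{sec:covering}

\subsection{Some notation}

Let $X$ be normal of pure dimension $n\geq3$, and let $Z$ be a component of $X_{\rm sing}$ of codimension two. We use resolution of singularities and generic smoothness. A general point of $Z$ then has a Stein neighborhood $U$, embedded in an open subset of some $\C^r$, with a holomorphic map $p=(p_1,\dots,p_{n-2}):U\to\C^{n-2}$ and a resolution $\pi:\tilde U\to U$ such that:
\begin{itemize}
\item $U_{\rm sing}=Z\cap U$, and $p$ maps this set biholomorphically onto the ball of radius $2$;
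\item $\pi$ is biholomorphic over $U\setminus Z$, and $E=\pi^{-1}(Z)$ is a simple normal crossing divisor with components $E_1,\dots,E_d$;
\item $p\circ\pi$ is a submersion on $\tilde U$, on each $E_i$ and on all their non-empty intersections.
\end{itemize}
We write $p$ for $p\circ\pi$ and identify $\tilde U\setminus E$ with $U\setminus Z$. Each $E_i$ is a smooth family of compact connected curves, and the components of $E_i\cap E_j$ are sections of $p$. The intersection numbers $E_i\cdot E_j$ are taken in a fibre of $p$. They form a negative definite matrix, and the dual graph $\Gr$ is connected. It contains a cycle exactly when the transversal graph does.

\emph{For the rest of this section, we assume that $\Gr$ contains a cycle.} After blowing up the sections $E_i\cap E_j$, we may assume that $\Gr$ has no multiple edges. All estimates below are made near $E$ and over the ball $|p|\leq1$.

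Let the edge between $E_1$ and $E_2$ lie on a cycle. Near $E_1\cap E_2$, choose coordinates $(z_1,z_2,p)$, valid for $|z_1|,|z_2|<2$, in which $E=\{z_1z_2=0\}$ and $E_1=\{z_2=0\}$. Choose thin tubular neighborhoods $\Nb_i$ of the $E_i$ and put $\Nb=\bigcup\Nb_i$. We arrange that $\Nb_i$ meets $\Nb_j$ only if $E_i$ meets $E_j$, and that no three of them meet. We also arrange that
$$\Cut=\Nb\cap\{|z_1|=1\}$$
is a closed real hypersurface in $\Nb$ which meets only $\Nb_1$.

Cut $\Nb$ along $\Cut$ and glue infinitely many copies in a chain. This gives a covering $\hat\Nb\to\Nb$, whose deck group is generated by a transformation $\gamma$. The lifts $\Cut_k=\gamma^k\Cut_0$ of $\Cut$ separate $\hat\Nb$. Since $\Cut$ separates $\Nb_1$, the covering is trivial over each $\Nb_i$. We label the lifts $E_v\subset\Nb_v$ of $E_i\subset\Nb_i$ by pairs $v=(i,k)$, $k\in\Z$, with $\gamma(i,k)=(i,k+1)$. We do this so that $E_{(1,k)}$ meets $E_{(2,k+1)}$, and all other intersections are between components with the same $k$.

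Let $\ell_i\geq0$ be minus the logarithm of the squared norm of the canonical section of $\Ok(E_i)$. We choose the metric so that $\ell_i$ has support in $\Nb_i$, and put
$$t=\ell_1+\dots+\ell_d.$$
The sets $\{t>t_0\}$ shrink to $E$ as $t_0\to\infty$. The function $\ell_v$ is the lift of $\ell_i$ to $\Nb_v$, extended by zero. Other functions and forms on $\Nb$ keep their names when pulled back.

We normalize $dd^c=\frac{i}{2\pi}\partial\dbar$. Then $dd^c\ell_i$ extends smoothly across $E_i$, and its integral over a fibre of $E_j$ is $E_i\cdot E_j$. For a $(1,0)$-form $\alpha$ we write $|\alpha|^2=\frac i{2\pi}\alpha\wedge\bar\alpha$. For real $(1,1)$-forms, $|\Theta|\leq\Theta'$ means $-\Theta'\leq\Theta\leq\Theta'$. The signs $\lesssim$ and $\sim$ denote one-sided and two-sided bounds up to constants. Finally, $\omega$ is a Hermitian form on $\tilde U$, and psh means plurisubharmonic.

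\subsection{The depth function}

Levi forms will be compared with a metric of the type introduced by Saper \cite{Sa}.

\begin{lma}\label{lma:tau}
For $t_0$ large, there is a smooth function $\tau\sim t^{1/2}$ on $\{t_0<t<\infty\}$ such that $-\tau$ is psh. The form $\beta=dd^c(-\log\tau)$ satisfies $\beta\geq|\partial\log\tau|^2$ and
\begin{equation}\label{eq:beta}
\beta\gtrsim\frac\omega t+\frac1{t^2}\sum_i|\partial\ell_i|^2+\sum_j|dp_j|^2.
\end{equation}
\end{lma}

\begin{proof}
By negative definiteness, the vectors $c$ with $c_i>0$ and $\sum_jc_jE_j\cdot E_i<0$ for all $i$ form a non-empty open cone in $\R^d$. Choose a basis $c^1,\dots,c^d$ of $\R^d$ consisting of integer vectors in this cone. Each bundle $\Ok(-\sum_i c^\alpha_iE_i)$ is ample on the fibres of $\pi$, so it has a metric of positive curvature near $E$. Hence there are functions
$$t_\alpha=\sum_ic_i^\alpha\ell_i+\text{a smooth function on }\tilde U$$
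with $-dd^ct_\alpha\gtrsim\omega$ near $E$. We have $t_\alpha\sim t$ for $t$ large. Put
$$\tau=(2-|p|^2)^{1/2}(t_1\cdots t_d)^{1/(2d)}.$$
This is a geometric mean of positive plurisuperharmonic functions. So $-\tau$ is psh, which is the same as $\beta\geq|\partial\log\tau|^2$. Moreover,
$$dd^c(-\log t_\alpha)=\frac{-dd^ct_\alpha}{t_\alpha}+\frac{|\partial t_\alpha|^2}{t_\alpha^2}.$$
Each $\partial\ell_i$ is a linear combination of the $\partial t_\alpha$ and a smooth form. This gives \eqref{eq:beta}.
\end{proof}

\subsection{Weights on the dual graph}

\begin{lma}\label{lma:weights}
There is a number $\mu>1$ with the following property. For $\kappa=\mu$ and for $\kappa=1/\mu$, there are positive numbers $m_v$ such that $m_{\gamma v}=\kappa m_v$ and $\sum_wm_wE_w\cdot E_v=0$ for all $v$.
\end{lma}

\begin{proof}
Let $A(\kappa)$ be the matrix $(E_i\cdot E_j)$ with the entries $(1,2)$ and $(2,1)$ replaced by $\kappa$ and $1/\kappa$. We need a positive vector $(m_i)$ in its kernel, for then $m_{(i,k)}=\kappa^km_i$ will do.

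For $c$ large, $A(\kappa)+cI$ is non-negative and irreducible. By the Perron--Frobenius theorem, the largest real eigenvalue $r(\kappa)$ of $A(\kappa)$ is continuous in $\kappa$ and has a positive eigenvector. We have $r(1)<0$. If the chosen edge lies on a cycle of length $l$, then $(A(\kappa)+cI)^l$ has a diagonal entry at least $\kappa$, so $r(\kappa)\geq\kappa^{1/l}-c$. Hence $r(\mu)=0$ for some $\mu>1$. Since $A(1/\mu)$ is the transpose of $A(\mu)$, also $r(1/\mu)=0$.
\end{proof}

\subsection{Levi form estimates for the covering}

\begin{prop}\label{prop:ab}
For $t_0$ large, there are smooth positive functions $a$ and $b$ on the part $\{t_0<t<\infty\}$ of $\hat\Nb$ such that
\begin{gather}
a\circ\gamma=\mu a,\qquad b\circ\gamma=\mu^{-1}b,\label{eq:equi}\\
a\sim\mu^kt,\qquad b\sim\mu^{-k}t\qquad\text{on }\Nb_{(i,k)},\label{eq:size}\\
|dd^ca|\lesssim a\,\tau^{-1}\beta,\qquad|dd^cb|\lesssim b\,\tau^{-1}\beta.\label{eq:levi}
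\end{gather}
The constants do not depend on $k$.
\end{prop}

\begin{proof}
Take $\kappa=\mu^{\pm1}$ and $m_v$ from Lemma \ref{lma:weights}, and put $f_0=\sum_vm_v\ell_v$. The smooth form $dd^cf_0$ has integral zero over every fibre of every $E_v$. We solve the Poisson equation on these curves, smoothly in $p$, and extend the solution to $\Nb_v$. This gives a smooth function $\phi_v$ such that $dd^c(f_0+\phi_v)$ restricts to zero on each fibre of $E_v$. We make the choice for $k=0$, with bounded derivatives up to order two, and extend it by $\phi_{\gamma v}\circ\gamma=\kappa\phi_v$.

Let $\chi$ be a smooth function on $\R$ which is $0$ below $1/4$ and $1$ above $3/4$, and put
$$f=f_0+\sum_v\chi(\ell_v/t)\,\phi_v.$$
Then $f\circ\gamma=\kappa f$, and $f\sim\kappa^kt$ on $\Nb_{(i,k)}$. Since $\tau\sim t^{1/2}$, it remains to show that $|dd^cf|\lesssim t^{1/2}\beta$ on the sets $\Nb_{(i,0)}$.

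Suppose that $\ell_v\geq t/4$ at a point, and let $z$ be a local equation of $E_v$, taken from a fixed finite atlas. Then $|z|^2\lesssim e^{-t/4}$, and $\partial\ell_v+dz/z$ is smooth. By \eqref{eq:beta},
\begin{equation}\label{eq:dz}
|dz|^2\lesssim|z|^2\big(|\partial\ell_v|^2+\omega\big)\lesssim\beta.
\end{equation}
At each point at most two of the $\ell_v$ are non-zero, so there are two cases.

Assume first that $\ell_v,\ell_w\geq t/4$ with $v\neq w$. The local equations of $E_v$ and $E_w$, together with $p$, are coordinates. So $\omega\lesssim\beta$ by \eqref{eq:dz} and \eqref{eq:beta}. By \eqref{eq:beta} we also have $|\partial(\ell_v/t)|^2\lesssim\beta$ and $|dd^c(\ell_v/t)|\lesssim\beta$, and likewise for $w$. Hence $|dd^cf|\lesssim\beta$.

Assume next that $\ell_v>3t/4$. Then $f=f_0+\phi_v$ near the point. In coordinates $(c,z,p)$, the coefficient of $dc\wedge d\bar c$ in $dd^cf$ is $O(|z|)$, and all other coefficients are bounded. The Cauchy--Schwarz inequality gives
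$$|dd^cf|\lesssim\big(|z|+t^{-1/2}\big)|dc|^2+t^{1/2}\Big(|dz|^2+\sum_j|dp_j|^2\Big).$$
By \eqref{eq:beta} and \eqref{eq:dz}, the right-hand side is $\lesssim t^{1/2}\beta$.
\end{proof}

A change of exponent absorbs the error in \eqref{eq:levi}. For $f\in\{a,b\}$ and $\epsilon\leq1/2$, put
$$f_\epsilon=f^{1-2\epsilon}\tau^\epsilon.$$

\begin{lma}\label{lma:powers}
Fix $\epsilon\neq0$. Where $\tau$ is large enough, $-f_\epsilon$ is strictly psh if $\epsilon>0$, and $f_\epsilon$ is strictly psh if $\epsilon<0$.
\end{lma}

\begin{proof}
Direct computation gives
$$\frac{dd^cf_\epsilon}{f_\epsilon}=(1-2\epsilon)\frac{dd^cf}f-\epsilon\Big(\beta-\tfrac12|\partial\log\tau|^2+2(1-2\epsilon)\big|\partial\log f-\tfrac12\partial\log\tau\big|^2\Big).$$
The form in the large parentheses is at least $\beta/2$ by Lemma \ref{lma:tau}. The first term is $O(\tau^{-1}\beta)$ by \eqref{eq:levi}.
\end{proof}

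For $R$ large, let
$$W=\{x\in\Nb\setminus E:\ |p|<1,\ t>t_0,\ \tau>R\},$$
and let $\hat W$ be its preimage in $\hat\Nb$. We take $R$ so large that $\tau>R$ implies $t>2t_0$, and we will enlarge $R$ finitely many times. The set $W$ lies in $X_{\rm reg}$ and is relatively compact in $U$.

\begin{cor}\label{cor:stein}
For all large $R$, the manifold $\hat W$ is Stein.
\end{cor}

\begin{proof}
The function
$$(a^2+b^2)\tau^{-1/2}+\frac1{\tau-R}+\frac1{1-|p|^2}$$
is strictly psh by Lemma \ref{lma:tau} and Lemma \ref{lma:powers} with $\epsilon=-1/2$. By \eqref{eq:size}, its first term is $\sim\mu^{2|k|}t^{7/4}$ on $\Nb_{(i,k)}$. So it is an exhaustion function.
\end{proof}

\subsection{From plurisubharmonic functions to the $\dbar$-equation}

Both theorems will be deduced from the next lemma. The Koszul argument in its proof is standard, cf.\ \cite[Remark 6.1]{Co}.

\begin{lma}\label{lma:criterion}
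Let $\Omega$ be a Riemann domain over $W$. Assume that $p_1$ maps $\Omega$ into a bounded domain $S\subset\C$ whose boundary consists of finitely many disjoint circles, and that:
\begin{itemize}
\item[(i)] the part of $\Omega$ where $p_1\in V$ is Stein, for every simply connected domain $V\subset S$;
\item[(ii)] there is a sequence in $\Omega$, whose image in $X$ converges to a point of $Z$, on which every smooth strictly psh function on $\Omega$ is bounded above.
\end{itemize}
Then $\Omega$ is locally Stein over $X$, and $H^{0,1}(\Omega')\neq0$ for some component $\Omega'$ of $\Omega$.
\end{lma}

\begin{proof}
Points of $X$ outside $\overline W$ have neighborhoods with empty preimage. For $x\in\overline W$, a small disc $V$ around $p_1(x)$ meets $S$ in a simply connected domain or not at all. So $U\cap p_1^{-1}(V)$ has Stein preimage.

The domain $S$ is a union of two simply connected domains. Thus $\Omega$ is a union of two Stein open sets, and $H^q(\Omega,\Ok)=0$ for $q\geq2$. Suppose that also $H^1(\Omega,\Ok)=0$. Let $f_1,\dots,f_r$ be the coordinates of $\C^r\supset U$, centered at the limit point in (ii). They have no common zero on $\Omega$, so their Koszul complex is an exact complex of free sheaves. These sheaves are acyclic, so the complex of global sections is exact too. Hence $\sum f_jg_j=1$ for some $g_j\in\Ok(\Omega)$. The function $\sum|f_j|^2+\sum|g_j|^2$ is strictly psh and at least $1/\sum|f_j|^2$. This contradicts (ii). So $H^{0,1}(\Omega)\neq0$, and the same holds for some component.
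\end{proof}

Every component of a locally Stein Riemann domain is again locally Stein.

\section{Riemann domains}\label{sec:riemann}

\subsection{The case of a cycle}

We keep the assumptions of Section \ref{sec:covering}. Let $S=\{1/4<|s|<1/2\}$. Let $\tilde S\to S$ be its universal covering, and let $\delta$ generate the deck group. For an integer $\nu\geq1$, put
$$\Omega_\nu=\{(\sigma,z)\in\tilde S\times\hat W:\ \sigma\text{ lies over }p_1(z)\}\big/\big\langle(\delta,\gamma^\nu)\big\rangle.$$
This is a covering of $W\cap p_1^{-1}(S)$. Over a simply connected domain $V\subset S$, it is biholomorphic to $\hat W\cap p_1^{-1}(V)$. So it satisfies (i) of Lemma \ref{lma:criterion}, by Corollary \ref{cor:stein}.

\begin{prop}\label{prop:riemann}
For $\nu$ large, $\Omega_\nu$ satisfies (ii) of Lemma \ref{lma:criterion}.
\end{prop}

\begin{proof}
We work in the slice where $p_2,\dots,p_{n-2}$ vanish. Take $R$ so large that $-g$ is strictly psh on $\hat W$, where $g=a_{1/4}+b_{1/4}$. On the hypersurfaces $\Cut_k$, put $x=\log(1/|z_2|)$. Then $t\sim x$ there, and \eqref{eq:size} gives
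\begin{equation}\label{eq:g}
g\sim\mu^{|k|/2}x^{5/8}\qquad\text{on }\Cut_k.
\end{equation}
Fix $x_0$ such that $x\geq x_0$ implies $\tau\geq R+1$ on $\Cut$.

Choose a closed disc $\Delta_0\subset\tilde S$ disjoint from $\delta^{\pm1}\Delta_0$. Choose a smoothly bounded, simply connected domain $S_0\Subset\tilde S$ containing these three discs. Let $\psi$ be the harmonic function on $S_0\setminus\Delta_0$ with boundary values $1$ on $\partial\Delta_0$ and $0$ on $\partial S_0$. Let $\theta>0$ be its minimum on $\delta\Delta_0\cup\delta^{-1}\Delta_0$. None of these choices depends on $\nu$.

Let $u$ be a smooth strictly psh function on $\Omega_\nu$. We view it as a function of $(\sigma,z)$ with $u(\delta\sigma,\gamma^\nu z)=u(\sigma,z)$. Put
$$\Mx(T)=\sup\{u(\sigma,z):\ \sigma\in\Delta_0,\ z\in\Cut_0,\ \tau\geq R+1,\ x\leq T\},$$
and let $\Mx'(T)$ be the same supremum with $\sigma\in\delta\Delta_0\cup\delta^{-1}\Delta_0$. These are suprema over compact sets. Below, $C_u$ denotes a constant independent of $T$.

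\medskip
\emph{Moving in a fibre.} By \eqref{eq:g}, there is a constant $c$ such that $g\leq cT^{5/8}$ at the points of $\Cut_0$ where $x\leq T$. Fix $\sigma\in\Delta_0$. In the surface over $\sigma$, consider the compact set of points which lie between $\Cut_{-\nu}$ and $\Cut_\nu$, these included, and satisfy
$$\tau\geq R+1,\qquad g\leq cT^{5/8}.$$
By Lemma \ref{lma:max}, the maximum of $u$ on this set is attained on $\{\tau=R+1\}$ or on $\Cut_{\pm\nu}$. Points of the first kind lie in a compact set independent of $T$ and $\sigma$. At points of the second kind, \eqref{eq:g} gives $x\leq c_1\mu^{-4\nu/5}T$, with $c_1$ independent of $\nu$. We move them to $\Cut_0$ by the invariance of $u$, and obtain
\begin{equation}\label{eq:step1}
\Mx(T)\leq\max\big\{C_u,\ \Mx'(c_1\mu^{-4\nu/5}T)\big\}.
\end{equation}

\medskip
\emph{Moving along the base.} Consider a point $(\sigma',z')$ which competes in $\Mx'(T)$. If $x(z')\leq x_0$, it lies in a fixed compact set. Otherwise, put $\lambda=(x(z')-x_0)/\psi(\sigma')$, so that $0<\lambda\leq T/\theta$. In the coordinates on $\Cut_0$, the point lies in the compact set
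$$\{\sigma\in\overline{S_0\setminus\Delta_0},\quad z_1=z_1',\quad\log(1/|z_2|)=x_0+\lambda\psi(\sigma)\}.$$
Since $\psi$ is harmonic, this set is foliated by complex curves over $S_0\setminus\Delta_0$. So the maximum of $u$ on it is attained over $\partial S_0$, where $x=x_0$, or over $\partial\Delta_0$, where $x=x_0+\lambda$. Hence
\begin{equation}\label{eq:step2}
\Mx'(T)\leq\max\{C_u,\ \Mx(x_0+T/\theta)\}.
\end{equation}

Choose $\nu$ such that $c_1\mu^{-4\nu/5}\leq\theta/2$. Then \eqref{eq:step1} and \eqref{eq:step2} give
$$\Mx(T)\leq\max\{C_u,\ \Mx(x_0+T/2)\}.$$
By iteration, $\Mx(T)\leq\max\{C_u,\Mx(2x_0+1)\}$ for all $T$. So any sequence in $\Cut_0$ with $z_2\to0$, over a fixed $\sigma\in\Delta_0$, is as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:riemann}}

If the transversal graph contains a cycle, the theorem follows from Proposition \ref{prop:riemann} and Lemma \ref{lma:criterion}. Otherwise the graph is a tree with at least two nodes. We produce a cycle by passing to a finite covering.

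Let $L$ be the link of the transversal singularity. An edge on the path between two nodes corresponds to a torus $T\subset L$, which splits $L$ into two pieces $L_1$ and $L_2$. We use two facts from three-dimensional topology. First, $L$ is irreducible and $T$ is incompressible \cite{Ne}, so $L$ is a Haken manifold. Second, every abelian subgroup of the fundamental group of a Haken manifold is an intersection of subgroups of finite index \cite{Ha}.

Since $T$ is the whole boundary of $L_j$, the map $H_1(T;\R)\to H_1(L_j;\R)$ is not injective. So $\pi_1(T)$ is a proper subgroup of $\pi_1(L_j)$. By the second fact, there is a finite quotient of $\pi_1(L)$ in which the image of $\pi_1(T)$ is properly contained in the images of both $\pi_1(L_1)$ and $\pi_1(L_2)$. Let $L'\to L$ be the corresponding regular covering. Every piece of $L'$ over $L_1$ or $L_2$ has at least two boundary tori. A finite graph with all valences at least two contains a cycle, so some torus over $T$ does not separate $L'$.

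After shrinking $U$, the set $U\setminus Z$ is homeomorphic to the product of $L\times(0,1)$ with a ball. So $L'$ determines a finite unbranched covering of $U\setminus Z$. By \cite{GR}, it extends to a finite map $U'\to U$ with $U'$ normal. The transversal singularity of $U'$ has link $L'$. To resolve it, one normalizes the pullback of the given resolution and resolves the cyclic quotient singularities over the double points. The tori over $T$ correspond to edges of the resulting graph, which therefore contains a cycle.

The first case now gives a connected, locally Stein Riemann domain $\Omega$ over $U'$ with $H^{0,1}(\Omega)\neq0$. Its image is relatively compact in $U'$ and avoids the preimage of $Z$. So $\Omega$ is also a Riemann domain over $X_{\rm reg}$. It is locally Stein over $X$, because the preimage in $U'$ of a small Stein neighborhood in $U$ is a disjoint union of small Stein neighborhoods. \qed

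\section{Open subsets}\label{sec:open}

In this section $n\geq4$, and the assumptions of Section \ref{sec:covering} are in force. We denote the unit disc by $\Delta$ and the upper half-plane by $\Hh$.

\subsection{A bundle of half-planes}

Let $N=320$, and let $S_1\subset\C$ be a disc with $N$ disjoint closed discs removed. Write $S_1=\Delta/\Gamma$, where $\Gamma$ is freely generated by automorphisms $\delta_1,\dots,\delta_N$ of $\Delta$. Choose $M=\mu^\nu\geq2$, with $\nu$ an integer, so large that Lemma \ref{lma:discs} applies. Let $\Gamma$ act on $\Delta\times\C$ through the generators
$$g_j(\sigma,w)=\Big(\delta_j\sigma,\ \frac wM+\frac jN\Big).$$
The function $h=\im w$ is pluriharmonic and satisfies $h\circ g_j=h/M$.

Lemma \ref{lma:discs} provides a compact set $Q\subset\Delta\times\Hh$, a harmonic function $\psi(w)$, and compact pieces of curves $\Sigma_q$ through the points $q\in Q$. All the $\Sigma_q$ lie in one compact set $K\subset\Delta\times\Hh$. They will show that $\Delta\times\Hh$ carries no function which could control $a$ in the way that $h$ controls $b$.

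The quotient $(\Delta\times\C)/\Gamma$ is an affine line bundle over the open Riemann surface $S_1$, so it is holomorphically trivial. Thus there are holomorphic functions $F$ and $H$ on $\Delta$, with $F$ nowhere zero and $F\circ\delta_j=F/M$, such that $\zeta=(w-H)/F$ is $\Gamma$-invariant. This identifies the quotient with $S_1\times\C$.

Choose a slightly smaller domain $S\Subset S_1$, again bounded by $N+1$ circles, and a radius $r_0$, such that
$$B=S\times\{|\zeta|<r_0\}$$
contains the image of $K$. After a homothety of $\C^2$, we may assume that $B$ lies in the ball of radius $1/2$. Let $\tilde B\subset\Delta\times\C$ be the preimage of $B$. The function $h/|F|$ is continuous and $\Gamma$-invariant. So there is a constant $C_0$ such that
\begin{equation}\label{eq:hF}
h\leq C_0|F|\ \text{ on }\tilde B,\qquad h\geq C_0^{-1}|F|\ \text{ on }K.
\end{equation}

\subsection{The domain}

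Let
$$\mathcal X=\{(q,z)\in\tilde B\times\hat W:\ q\text{ lies over }(p_1(z),p_2(z))\}.$$
This is a Riemann domain over $W$. The group $\Gamma$ acts on it by $g_j(q,z)=(g_jq,\gamma^\nu z)$. Put $\rho=|F|\tau^{-1/2}$. Each $g_j$ divides the three functions $b$, $h$ and $\rho$ by $M$.

Since $\log|F|$ is pluriharmonic, $dd^c\rho\geq\frac12\rho\beta$. On the set $\{b<2\mu C_0|F|\}$, estimate \eqref{eq:levi} gives $|dd^cb|\lesssim\tau^{-1/2}\rho\beta$. After enlarging $R$, we therefore have that
\begin{equation}\label{eq:rho}
\rho+b\ \text{ and }\ \rho-b\ \text{ are strictly psh on }\{b<2\mu C_0|F|\}.
\end{equation}
By \eqref{eq:hF}, this set is a neighborhood of $\{b\leq\mu h\}$ in $\mathcal X$.

Let $\epsilon\in(0,1/2]$ be given by $M^{2\epsilon}=2$. Enlarging $R$ once more, we may assume by Lemma \ref{lma:powers} that $-a_\epsilon$ is strictly psh on $\hat W$. By \eqref{eq:equi},
\begin{equation}\label{eq:aeps}
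a_\epsilon\circ g_j=\frac M2\,a_\epsilon.
\end{equation}
Now define the $\Gamma$-invariant open set
$$\hat D=\{h+\rho<b<\mu h-\rho\}\subset\mathcal X,$$
and put $D=\hat D/\Gamma$.

\begin{lma}\label{lma:embedded}
The map $D\to W$ is injective, and $D$ satisfies (i) of Lemma \ref{lma:criterion}.
\end{lma}

\begin{proof}
Take two points of $\hat D$ over the same point of $W$. After applying an element of $\Gamma$, they have the form $(q,z)$ and $(q,\gamma^kz)$. Both $b(z)$ and $\mu^{-k}b(z)$ lie strictly between $h(q)$ and $\mu h(q)$, so $k=0$.

Let $V\subset S$ be a simply connected domain. A lift of $V$ to $\Delta$ identifies $D\cap p_1^{-1}(V)$ with an open subset of the Stein manifold $\hat W\cap\{p_1\in V,\ |p_2|<r_0\}$. This subset is given by the inequalities $\rho-b+h<0$ and $\rho+b-\mu h<0$. By \eqref{eq:rho}, their left-hand sides are psh near its closure. So it is locally Stein in a Stein manifold, and hence Stein by \cite{DG}.
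\end{proof}

\subsection{Proof of Theorem \ref{thm:open}}

By Lemmas \ref{lma:embedded} and \ref{lma:criterion}, it remains to verify (ii) of Lemma \ref{lma:criterion} for $D$. We work in the slice where $p_3,\dots,p_{n-2}$ vanish.

Consider the $\Gamma$-invariant slab
$$P=\{|b-\sqrt\mu\,h|\leq\rho\}\subset\mathcal X.$$
By \eqref{eq:hF}, there is $R'>R$ such that $2\rho<(\sqrt\mu-1)h$ whenever $q\in K$ and $\tau\geq R'$. Thus
$$P_K=\{(q,z)\in P:\ q\in K,\ \tau\geq R'\}$$
is contained in $\hat D$. On $P_K$ we have $b\sim1$. By \eqref{eq:size}, it follows that $a\sim t^2$ there, and that $\mu^k\sim t$ on $P_K\cap\Nb_{(i,k)}$. Consequently $a_\epsilon$ is bounded below on $P_K$ by a positive constant, and its sublevel sets in $P_K$ are compact. The set $P_K\cap\{\tau=R'\}$ is compact as well.

Let $u$ be a smooth strictly psh function on $D$, viewed as a $\Gamma$-invariant function on $\hat D$. Let $C_u$ be its supremum on $P_K\cap\{\tau=R'\}$. For $T>0$, put
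$$\Mx(T)=\sup\{u(q,z):\ (q,z)\in P_K,\ q\in Q,\ a_\epsilon\leq T\}.$$
We claim that
\begin{equation}\label{eq:iterate}
\Mx(T)\leq\max\{C_u,\ \Mx(T/2)\}.
\end{equation}

Let $(q,z)$ compete in $\Mx(T)$. By Lemma \ref{lma:discs} (ii), this point belongs to the compact set
$$L=\{(q',z')\in P_K:\ q'\in\Sigma_q,\ a_\epsilon(z')\leq T\psi(q')\}.$$
Let $(q',z')$ be a point of $L$ where $u|_L$ is maximal.

Suppose that $\tau(z')>R'$ and that $q'$ is an interior point of $\Sigma_q$. Near $(q',z')$, the set $L$ lies in a complex submanifold of dimension three, fibred in surfaces over $\Sigma_q$. In this submanifold it is defined by
$$\rho+b-\sqrt\mu\,h\geq0,\qquad\rho-b+\sqrt\mu\,h\geq0,\qquad T\psi-a_\epsilon\geq0.$$
All three functions are strictly psh. The first two add up to $2\rho>0$, so they do not vanish at the same point. Hence at most two of the three vanish at $(q',z')$. This contradicts Lemma \ref{lma:max}.

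So $\tau(z')=R'$, or $q'$ is a boundary point of $\Sigma_q$. In the first case, $u(q',z')\leq C_u$. In the second case, $\psi(q')\neq0$ because $a_\epsilon>0$. Lemma \ref{lma:discs} (iii) then gives $\psi(q')\leq M/4$ and $q'\in g_jQ$ for some $j$. The point $g_j^{-1}(q',z')$ lies in $P_K$ and over $Q$. By \eqref{eq:aeps}, the value of $a_\epsilon$ at this point is at most
$$\frac2M\cdot T\cdot\frac M4=\frac T2.$$
Thus $u(q',z')\leq\Mx(T/2)$, and \eqref{eq:iterate} is proved.

For small $T$, no point competes in $\Mx(T)$. Iterating \eqref{eq:iterate}, we conclude that $u\leq C_u$ on the whole part of $P_K$ over $Q$.

Finally, fix $q\in Q$. In the corresponding fibre of $p$, the curve cut out by $E$ contains a loop which crosses $\Cut$ exactly once. We can push it off $E$, within the fibre, to a sequence of loops on which $\tau\to\infty$ uniformly. The preimage of each loop in $\hat W$ is a $\gamma$-invariant path. By \eqref{eq:equi}, $b$ takes every positive value on this path, so it contains a point with $b=\sqrt\mu\,h(q)$. These points eventually lie in $P_K$, and their images in $X$ converge to a point of $Z$. They do not depend on $u$, so they form the required sequence. \qed

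\appendix

\section{Two elementary lemmas}\label{sec:app}

\begin{lma}\label{lma:max}
Let $u,f_1,\dots,f_r$ be smooth strictly psh functions near $0\in\C^m$, with $0\leq r<m$ and $f_j(0)=0$. Then the restriction of $u$ to $\{f_1\geq0,\dots,f_r\geq0\}$ has no local maximum at $0$.
\end{lma}

\begin{proof}
By Taylor's formula, there are holomorphic polynomials $P_j$ with $P_j(0)=0$ and $f_j\geq\operatorname{Re}P_j$ near $0$. Their common zero set has positive dimension at $0$. So the set in question contains a non-constant holomorphic disc through $0$. On this disc $u$ is subharmonic, and it is not constant near the center.
\end{proof}

\begin{lma}\label{lma:discs}
Let $N=320$, and let $\delta_1,\dots,\delta_N$ be automorphisms of $\Delta$. Put
$$g_j(\sigma,w)=\Big(\delta_j\sigma,\frac wM+\frac jN\Big),\qquad Q=\{|\sigma|\leq\tfrac12\}\times\{|w-i|\leq\tfrac12|w+i|\}.$$
If $M$ is large enough, there are a compact set $\Sigma\subset\Hh$, a function $\psi(w)$ which is harmonic near $\Sigma$, and holomorphic functions $\sigma_q:\Hh\to\Delta$ for $q\in Q$, such that the graphs $\Sigma_q=\{(\sigma_q(w),w):w\in\Sigma\}$ have the following properties.
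\begin{itemize}
\item[(i)] They lie in a compact subset of $\Delta\times\Hh$ which does not depend on $q$.
\item[(ii)] We have $q\in\Sigma_q$ and $\psi(q)\geq1$.
\item[(iii)] If $q'\in\Sigma_q$ lies over $\partial\Sigma$, then either $\psi(q')=0$, or $\psi(q')\leq M/4$ and $q'\in g_jQ$ for some $j$.
\end{itemize}
\end{lma}

\begin{proof}
Let $D_0$ be the second factor of $Q$. On $D_0$ we have $\im w\geq1/3$ and $|w|\leq3$. Put $x_j=j/N$ and $D_j=x_j+D_0/M$. For $M$ large, the discs $D_0,\dots,D_N$ are disjoint. Let
$$G_j(w)=\frac12\log\Big(1+\frac{4\im w}{M\,|w-x_j-i/M|^2}\Big)$$
be the Green function of $\Hh$ with pole at $x_j+i/M$. On $D_0$,
$$G_j\geq\frac12\log\Big(1+\frac4{75M}\Big)\geq\frac1{40M}.$$
On $\partial D_j$ we have $G_j=\log2$, while the other $G_l$ tend uniformly to $0$ as $M\to\infty$. Put
$$\psi=\frac M4\sum_{j=1}^NG_j-1,\qquad\Sigma=\{\psi\geq0\}\setminus\bigcup_{j=1}^N\operatorname{int}D_j.$$
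Then $\Sigma$ is compact, and $\psi\geq N/160-1=1$ on $D_0$. For $M$ large, $\psi\leq M/4$ on each $\partial D_j$, $j\geq1$.

It remains to find the functions $\sigma_q$. Put $\eta=M^{-1/2}$ and
$$e_j(w)=\frac{i\eta}{w-x_j+i\eta}.$$
On $\Hh$ we have $|e_j|\leq\min\{1,\eta/|w-x_j|\}$, and so $\sum_j|e_j|\leq1+2N^2\eta$. As $M\to\infty$, the suprema over $D_j$ of $|e_j-1|$ and of $|e_l|$, $l\neq j$, tend to $0$.

For $q=(\sigma_0,w_0)\in Q$, put
$$\Phi(\xi)=\frac{\xi+\sigma_0}{1+\bar\sigma_0\xi},\qquad\Lambda(w)=\frac{w-w_0}{w-\bar w_0},\qquad c_j=\frac{\Phi^{-1}(\delta_j0)}{\Lambda(x_j)}.$$
Since $|\Lambda(x_j)|=1$, we have $|c_j|\leq c$ for a constant $c<1$ independent of $q$ and $M$. For $M$ large, the function $\Lambda\sum_jc_je_j$ is therefore bounded by $(1+c)/2$ on $\Hh$. Define
$$\sigma_q=\Phi\Big(\Lambda\sum_{j=1}^Nc_je_j\Big).$$
This gives (i). Since $\sigma_q(w_0)=\sigma_0$, it also gives (ii). As $M\to\infty$, the supremum of $|\sigma_q-\delta_j0|$ over $D_j$ tends to $0$, uniformly in $q$. So the graph of $\sigma_q$ over $D_j$ lies in $g_jQ$ for $M$ large, which proves (iii).
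\end{proof}

\end{document}
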